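# KPZ universality for exclusion processes with open boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that open ASEP on the half-line converges to the half-space KPZ fixed point. This holds for every asymmetry, for general initial data, and throughout the critical and maximal-current regimes. We deduce it from a universality theorem that assumes neither integrability nor attractiveness. Every nondegenerate local exclusion dynamics with Bernoulli invariant measures and current $\rho(1-\rho)$ has, near equilibrium, the same KPZ-scale laws as TASEP, on the line, the half-line or an interval. The proof joins the dynamics to TASEP by a holomorphic family of contraction semigroups and shows that every Taylor coefficient of positive order vanishes in the limit.

## 1. Introduction

### 1.1 Previous results

Chen and Ding [CD] construct a half-space Yang–Baxter field whose first layer degenerates to open ASEP, and they obtain Tracy–Widom limits at the boundary. The question behind such results is whether these models have the full universal half-space scaling limit, and whether solvability matters. The best results known to us are the following.

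* **Open ASEP.** For fixed asymmetry and empty initial data, the one-point limit at the boundary was found by Barraquand, Borodin, Corwin and Wheeler [BBCW] at one critical point, and by He [He] across the phase diagram.
* **Half-space TASEP.** X. Zhang [Zh] constructed the half-space KPZ fixed point as its limit. Dauvergne and L. Zhang [DZ] constructed the half-space directed landscape. Polynuclear growth is treated in [PNG]. For ASEP, [DZ] identify fixed point convergence as the main missing ingredient and expect it to need new ideas; see also [PDL].
* **The line.** TASEP converges to the KPZ fixed point [MQR, DV], and so does ASEP [ACH]. Quastel and Sarkar [QS], following [QV], compare other models with TASEP through Dirichlet forms. They state the limit for finite-range exclusion with constant jump rates, from a dense class of random initial data. We take the idea of this comparison from them. We use none of their estimates and claim no priority for that special case.

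### 1.2 The universality theorem

Let $n\to\infty$ be the scaling parameter. Let $\Lambda$ be $\mathbb Z$, or $\{0,1,\dots\}$, or $\{0,\dots,N\}$ with $N\ge n$. A *height function* is a map $h:\Lambda\to\mathbb Z$ with increments $\pm1$. Put $\eta(x)=1$ if $h(x)-h(x-1)=1$, and $\eta(x)=0$ otherwise. A particle jump from $x$ to $x+1$ lowers $h(x)$ by $2$. The *flip* $\sigma_x$ changes $h(x)$ by $\pm2$ when this gives a height function, and otherwise does nothing.

Fix $R$. Let $|\varrho-\frac12|\le Rn^{-1/2}$, and let $\mu$ be the Bernoulli($\varrho$) product law of $\eta$. In TASEP, particles jump right at rate $1$, enter at a left end at rate $\varrho$, and leave at a right end at rate $1-\varrho$. Call its generator $L^0=\sum_xL^0_x$.

Consider a Markov generator $L=\sum_{x\in\Lambda}L_x$. The moves of $L_x$ change only heights within distance $R$ of $x$. Their rates are at most $R$ and depend only on the increments within distance $2R$ of $x$. Assume:

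* **(H1)** At distance more than $2R$ from the ends, $L_x$ is a translate of one fixed rule. On $\mathbb Z$ this rule preserves each Bernoulli($\rho$) measure and has mean current $\rho(1-\rho)$.
* **(H2)** $L$ preserves $\mu$.
* **(H3)** Every flip at $x$ can be realized by at most $R$ steps within distance $R$ of $x$, such that each step or its reverse is a move of rate at least $1/R$.

Examples include exclusion with any finite-range jump rates of mean displacement $1$ whose support generates $\mathbb Z$. One may add symmetric exchanges across each bond, at any rate depending on the other nearby sites. The resulting models are in general neither attractive nor of gradient type. Averaging the rates over Bernoulli($\varrho$) variables outside $\Lambda$ turns each such model into one with reservoirs.

**Theorem 1.** *Fix $\xi_1,\dots,\xi_m\in\mathbb R$. Let $0\le s_j\le Rn^{3/2}$ and $y_j\in\Lambda$, with $|y_i-y_j|\le Rn$. Put*
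$$\chi(h)=E_h\exp\Big(in^{-1/2}\sum_{j=1}^m\xi_j\,h_{s_j}(y_j)\Big)$$
*for the process generated by $L$, and let $\chi^0$ be the same function for TASEP. Under (H1)–(H3), $E_\mu|\chi-\chi^0|^2\to0$.*

Define the rescaled height and the critical window by
$$H_t(x)=n^{-1/2}h_{2tn^{3/2}}(\lfloor 2nx\rfloor)+nt,\qquad \varrho(\kappa)=\tfrac12-\tfrac{\kappa}{2\sqrt n}.$$
Let $\mathcal L^\kappa$, $\kappa\in[-\infty,\infty)$, be the half-space directed landscape of [DZ]. The half-space KPZ fixed point is
$$\mathfrak h^\kappa_t(y;f)=\sup_{x\ge0}\,\big[f(x)+\mathcal L^\kappa(x,0;y,t)\big].$$
Convergence of $H$ will always mean convergence of finite-dimensional distributions in $(t,y)$, $t>0$. Theorem 1 and the known TASEP limits give:

**Corollary 2.** *Assume (H1)–(H3) on the half-line, with $\varrho=\varrho(\kappa)$. Suppose that $H_0(0)$ is deterministic, that $\eta_0$ has law at most $C\mu$, and that $H_0\Rightarrow f$ locally uniformly. Then $H\Rightarrow\mathfrak h^\kappa(f)$, with $f$ independent of $\mathcal L^\kappa$. On $\mathbb Z$, with $\varrho=\frac12$, the same holds with the full-space KPZ fixed point.*

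### 1.3 Open ASEP

In half-line ASEP, particles jump right at rate $1+\lambda$ and left at rate $\lambda$. They enter at rate $\alpha$ and exit at rate $\gamma$. Fix $\lambda,\gamma\ge0$. For $\kappa\in\mathbb R$ take
$$\alpha=\varrho+\gamma\varrho/(1-\varrho),\qquad\varrho=\varrho(\kappa),$$
which is the condition for $\mu$ to be invariant. For $\kappa=-\infty$ take any fixed $\alpha>\gamma+\frac12$.

**Theorem 3.** *Let $f:[0,\infty)\to[-\infty,\infty)$ be upper semicontinuous and not identically $-\infty$. Let the initial data be deterministic, with $H_0(x)\le C(1+x)$. Suppose that $\limsup H_0(x_n)\le f(x)$ whenever $x_n\to x$, and that for each $x$ there are $x_n\to x$ with $H_0(x_n)\to f(x)$. Then $H\Rightarrow\mathfrak h^\kappa(f)$, for every $\kappa\in[-\infty,\infty)$.*

This includes empty and flat initial data. After a time change, the first layer of [CD] is the case $\kappa=0$. Their GOE limit for that layer is the marginal at $y=0$ for empty data.

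Theorem 3 is new for $\lambda>0$. Theorem 1 is new in the presence of a boundary, and for configuration-dependent rates it is new even on $\mathbb Z$. We do not treat other current functions, the discrete-time six-vertex model, or deterministic data for the general models.

### 1.4 Method

The difference $L-L^0$ is of divergence form. Hence $L^0+\theta(L-L^0)$ generates contractions for $\theta$ in a complex neighbourhood of $[0,1]$ that does not depend on $n$. It suffices to control the Taylor coefficients at $\theta=0$, and these involve only the TASEP semigroup.

We do not show that their Dirichlet energy is small. We show that it is carried by *peaks* of $h$, and that time-reversed TASEP quickly forgets a flip made at a peak. The exponent count closes because a certain Brownian cone exponent exceeds $4$.

A quantity is *negligible* if it is $O(n^{-k})$ for every $k$. An event holds *w.o.p.* if its complement has negligible probability. Constants never depend on $n$.

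## 2. Reduction to Taylor coefficients

Delete the sites at distance more than $n^2$ from $y_1$, and average the rates over Bernoulli($\varrho$) values of the deleted variables. This preserves (H1)–(H3), with a larger $R$, and takes TASEP to TASEP. Information travels at bounded speed w.o.p., so $\chi$ and $\chi^0$ change negligibly. Thus we may assume $\Lambda=\{0,\dots,N\}$ with $n\le N\le2n^2$.

Put $\xi=\sum_j\xi_j$. Let $\mathsf H$ be the finite-dimensional space of functions with $v(h+k)=e^{i\xi k/\sqrt n}v(h)$, with inner product $E_\mu\bar vw$. Give each $h$ the weight $\mu(\eta)$. All our operators commute with height shifts, and adjoints are taken with respect to these weights.

Let $E_I$ be conditional expectation given the heights outside $I$. Put
$$\nabla_x=1-E_{\{x\}},\qquad \nabla v=(\nabla_xv)_{x\in\Lambda},\qquad \nabla^*u=\sum_x\nabla_xu_x .$$
At interior sites $\nabla_xv=\frac12(v-v\circ\sigma_x)$. The usual formula for the Dirichlet form, together with (H3), gives
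$$-\operatorname{Re}\langle v,L^0v\rangle\ge\tfrac12\|\nabla v\|^2,\qquad-\operatorname{Re}\langle v,Lv\rangle\ge c\|\nabla v\|^2.\tag{1}$$
For an interval $I$ of interior sites, the spectral gap of symmetric exclusion (see [CLR]) gives
$$\|v-E_Iv\|^2\le C|I|^2\sum_{x\in I}\|\nabla_xv\|^2.\tag{2}$$

Let $P_s=e^{sL^0}$ and $\tau=Rn^{3/2}$. Write $\|u\|_\tau^2=\int_0^\tau\|u_s\|^2ds$ and $(Gu)_s=\int_0^sP_{s-r}\nabla^*u_r\,dr$. By (1), $w=Gu$ satisfies $\frac d{ds}\|w_s\|^2\le-\|\nabla w_s\|^2+2\|u_s\|\|\nabla w_s\|$. The same calculation applies to $P_sv$. Therefore
$$\int_0^\infty\|\nabla P_sv\|^2ds\le\|v\|^2,\qquad\sup_{s\le\tau}\|(Gu)_s\|\le\|u\|_\tau,\qquad\|\nabla Gu\|_\tau\le2\|u\|_\tau.\tag{3}$$

**Lemma 4.** *We have $B:=L-L^0=\nabla^*b\nabla$, where $b=(b_{xy})$ and $b_{xy}=0$ for $|x-y|>C$. Each operator $b_{xy}$ has bounded entries, and it reads and changes only the increments within distance $C$ of $x$.*

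*Proof.* Put $B_x=L_x-L^0_x$. In the bulk, $\phi_x=B_x^*1$ is a local function of $\eta$. It does not depend on the density, because bulk moves conserve particles.

Work on $\mathbb Z$ for a moment. By (H1), $\sum_xE_{1/2}[F\phi_x]=0$ for every local $F$. So the Walsh coefficients of $\phi_0$ sum to zero over each translation class. Hence $\phi_x=\psi_x-\psi_{x+1}$, where the $\psi_x$ are translates of a local function.

Let $X=\sum_{|y|\le M}y(\eta(y)-\rho)$ with $M$ large. The two dynamics have the same current, so
$$0=E_\rho[B_0X]=E_\rho[\phi_0X]=-\sum_y\operatorname{Cov}_\rho(\psi_0,\eta(y))=-\rho(1-\rho)\tfrac d{d\rho}E_\rho\psi_0 .$$
After subtracting a constant, $E_\rho\psi_0=0$ for all $\rho$. Thus $\psi_0$ has mean zero given the particle number in a fixed box. That is, $E_{I_x}\psi_x=0$ for a bounded interval $I_x$ around $x$.

Define $C_xv=E_{I_x}(\psi_xv)$. Then $C_x1=0$ and $C_x^*1=\psi_x$. So $\tilde B_x=B_x-C_x+C_{x+1}$ and its adjoint both kill constants. Telescoping gives
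$$B=B_{\rm left}+\sum_{x=M}^{N-M}\tilde B_x+B_{\rm right},$$
where the two end terms are local and kill constants. By (H2), $B_{\rm left}^*1+B_{\rm right}^*1=0$. These two functions depend on disjoint variables and have mean zero, so both vanish.

Each summand $A$ therefore acts in a bounded interval $I$ and satisfies $AE_I=E_IA=0$. The operator $\Delta_I=\sum_{x\in I}\nabla_x$ has a bounded inverse on the range of $1-E_I$. Extending this inverse by zero, we get $A=\sum_{x,y\in I}\nabla_x(\Delta_I^{-1}A\Delta_I^{-1})\nabla_y$. ∎

**Proposition 5.** *Let $F$ be any function of the form $\chi^0$. Put $w^{(0)}_s=P_sF$ and $w^{(k+1)}=Gb\nabla w^{(k)}$. Then $\sup_{s\le\tau}\|w_s^{(k)}\|\to0$ for every $k\ge1$.*

*Proof of Theorem 1, given Proposition 5.* Lemma 4 gives $|\langle v,Bv\rangle|\le C\|\nabla v\|^2$. By (1), $L^0+\theta B$ is dissipative for $\theta$ in a connected complex neighbourhood $U$ of $[0,1]$ that does not depend on $n$.

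Take any unit vectors $v_n$ and times $s=s(n)\le\tau$. The functions
$$\theta\mapsto\langle v_n,\,e^{s(L^0+\theta B)}F-P_sF\rangle$$
are holomorphic and bounded by $2$ on $U$, and they vanish at $0$. By Duhamel's formula their Taylor coefficients are $\langle v_n,w_s^{(k)}\rangle$, which tend to zero. By Montel's theorem the functions tend to zero on $U$. Taking $\theta=1$ gives $\|e^{sL}F-P_sF\|\to0$.

Order the times so that $s_1$ is the smallest, and put $F_1=e^{i\xi_1h(y_1)/\sqrt n}$. The Markov property gives $\chi=e^{s_1L}(F_1\tilde\chi)$ and $\chi^0=P_{s_1}(F_1\tilde\chi^0)$, where $\tilde\chi,\tilde\chi^0$ involve $m-1$ points. Induct on $m$, using $F=F_1\tilde\chi^0$ and the contraction property. ∎

Sections 3–6 prove Proposition 5.

## 3. Facts about TASEP

Put a Poisson clock at each site, with rate $1$ in the interior, $\varrho$ at the left end and $1-\varrho$ at the right end. A ring at $x$ applies the map $T_x$, which sets $h(x)=\max_{x'\sim x}h(x')-1$. Common clocks preserve both the order of heights and the order of particle configurations.

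If $T$ is a positive power of $n$, the following event $\mathcal G_T$ holds w.o.p.: during $[0,T]$, no clock rings more than $10T$ times, and no $10T$ consecutive sites ring in spatial order. On $\mathcal G_T$, for all initial data, heights move by at most $20T$ and information travels at most $10T$.

For height functions $h,g$, both $\max(T_xh+g)$ and $\max(h+T_xg)$ equal $\max_{z\ne x}(h+g)(z)$. Hence
$$\max(h_s+g)=\max(h_0+\hat g_s),\tag{4}$$
where $\hat g$ is TASEP started from $g$ and driven by the time-reversed clocks.

On $\mathbb Z$, let $W_s(z,y)$ be the height at $(s,y)$ started from $-|\cdot-z|$. The maps $T_x$ commute with maxima, so
$$h_s(y)=\max_z\,[h_0(z)+W_s(z,y)].$$
We call a maximizing $z$ a *maximizer for* $(s,y)$. By (4), $W_s(\cdot,y)$ is the reversed-clock evolution of $-|\cdot-y|$. In particular it is a height function, and $\hat g_s(z)=\max_y[W_s(z,y)+g(y)]$. Particle ordering gives
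$$W_s(\cdot,y)-W_s(\cdot,y')\ \text{ is nondecreasing if }y'\le y.\tag{5}$$

The proof of the next lemma adapts the method of [EJS].

**Lemma 6.** *Start TASEP on $\mathbb Z$ from Bernoulli($\rho$), with $\rho\in[\frac14,\frac34]$. For $0<r\le s$, with probability at least $1-2e^{-cr^3/s^2}$, every maximizer for $(s,y)$ is within $r$ of $y+(2\rho-1)s$.*

*Proof.* Let $h^{a,a'}$ start with $h_0(0)=0$ and independent increments, of mean $\tanh a$ on the left and $\tanh a'$ on the right. We claim that
$$E\,e^{(a-a')h_s^{a,a'}(y)}=e^{\varphi(a')-\varphi(a)},\qquad\varphi(a)=\tfrac s2\tanh a-y\log\cosh a.\tag{6}$$
Let $\rho_-,\rho_+$ be the two densities. Work first on a long interval, with entry rate $\rho_-$ and exit rate $1-\rho_+$. Give each jump from $0$ to $1$ the weight $e^{-2(a-a')}$.

Relative to the initial product measure, the inflow minus the outflow at a configuration $\eta$ has three parts. The bonds contribute $\eta_{\rm last}-\eta_{\rm first}$. The two ends contribute $\eta_{\rm first}-\rho_-$ and $\rho_+-\eta_{\rm last}$. So this measure is a left eigenvector of the weighted generator, with eigenvalue $\rho_+-\rho_-$. Multiplying by the moment generating function of the increments between $0$ and $y$ gives (6). Now let the interval increase to $\mathbb Z$.

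Let $\tanh a=2\rho-1$. By translation and reflection, it suffices to bound the probability of a maximizer $z\ge0$ when $y+s\tanh a\le-r$. Put $\theta=r/4s$ and couple the initial data monotonically. If $h^{a,a}$ has such a maximizer, so does $h^{a,a+\theta}$. In that case $h_s^{a+2\theta,a+\theta}(y)=h_s^{a,a+\theta}(y)$. By Cauchy–Schwarz and (6), the probability is at most
$$\exp\big(-\tfrac12[\varphi(a)-2\varphi(a+\theta)+\varphi(a+2\theta)]\big).$$
Finally, $\varphi''=-(s\tanh+\,y)/\cosh^2\ge cr$ on $[a,a+2\theta]$. ∎

Put $n_*=\lceil n\sqrt{\log n}\rceil$ and $J=\Lambda\cap[y_1-3n_*,y_1+3n_*]$.

**Lemma 7.** *Run TASEP on $\Lambda$ and on $J$ from the same $\mu$-distributed data, sharing all clocks except those at new ends of $J$. W.o.p. the heights at $y_1,\dots,y_m$ agree up to time $2\tau$.*

*Proof.* Let $h$ be either process. Let $\bar h$ be the stationary process on $\mathbb Z$ that extends its initial data and its interior clocks. Take $y$ at distance at least $n_*$ from the ends.

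Trace a path backwards from $(s,y)$. At each ring at its current site, let it jump to a neighbour where $\bar h$ is largest. Its position at time $r$ is a maximizer for the process restarted at $r$. Apply Lemma 6 at integer times, and finite speed over short times. W.o.p. the path stays within $n_*/2$ of $y$.

Following this path in $h$ gives $h_s(y)\ge\bar h_s(y)$. Both sides have mean $Eh_0(y)-2\varrho(1-\varrho)s$. Their difference is an integer with polynomially bounded second moment. So they are equal w.o.p. A disagreement lasts until the next ring at $y$, so integrating in $s$ gives equality for all $s\le2\tau$, w.o.p.

Apply this at $y=y_1\pm2n_*$, on each side where $J$ has a new end. The two processes agree at these sites at all times. Hence they agree in the enclosed region. ∎

We also use the two-species invariant measure [FM]. For $\rho_-<\rho_+$, run a stationary queue on $\mathbb Z$ from right to left, with Bernoulli($\rho_-$) arrivals and independent Bernoulli($\rho_+$) services. Let $\eta^-$ be the departures and $\eta^+$ the services. Each $\eta^\pm$ is Bernoulli($\rho_\pm$), and their joint law is invariant under TASEP with common clocks. By construction,
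$$(\eta^-(z))_{z>x}\ \text{ is independent of }\ (\eta^+(z))_{z\le x}.\tag{7}$$

## 4. Random walks in two cones

**Lemma 8.** *There is $\nu>4$ with the following property. Let $r\le n$, $D\ge1$ and $\varepsilon>0$. Let $S^1,\dots,S^4$ be independent $\pm1$ walks from $0$, with drifts at most $\min(\frac12,Cr^{-1/2})$ in absolute value. Then*
$$P\big(S^2\le\min(S^3,S^4)+D\text{ on }[0,r]\big)\le C_\varepsilon n^\varepsilon(D^2/r)^{3/4},$$
$$P\big(S^1\le S^2\le\min(S^3,S^4)+D\text{ on }[0,r]\big)\le C_\varepsilon n^\varepsilon(D^2/r)^{\nu/2}.$$

*Proof.* The density with respect to symmetric walks is bounded in every $L^q$, so Hölder's inequality removes the drifts. The coupling of [KMT] then replaces the walks by Brownian motions, with error at most $\log^2n$ w.o.p.

Brownian motion from a fixed point stays in a Lipschitz cone until time $t$ with probability $O(t^{-p/2})$. Here $p$ is the degree of the positive homogeneous harmonic function that vanishes on the boundary [BaS]. By scaling, it remains to find the two degrees.

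Use the orthonormal coordinates
$$u=\tfrac12(-S^1+S^2+S^3-S^4),\quad v=\tfrac12(-S^1+S^2-S^3+S^4),\quad w=\tfrac12(-S^1-S^2+S^3+S^4).$$
The first cone is $\{u<w,\ v<w\}$. It is a wedge of angle $2\pi/3$, so its degree is $3/2$.

The second cone is the half $\{u+v>0\}$ of the square cone $\{|u|,|v|<w\}$. Let $V$ be its harmonic function and $\nu$ its degree. By uniqueness, $V$ is symmetric in $u,v$. Extend $V$ to the square cone by odd reflection across $u+v=0$. Then $V(-u,-v,w)=-V(u,v,w)$.

If $V$ were even in $u$, it would also be even in $v$, contradicting this identity. So $V(u,v,w)-V(-u,v,w)$ is a nonzero harmonic function of degree $\nu$. It vanishes on the boundary of $\{0<u<w,\ |v|<w\}$. That cone is strictly contained in the wedge $\{0<u<w\}$, whose positive harmonic function $uw(w^2-u^2)$ has degree $4$. Strict domain monotonicity of Dirichlet eigenvalues on the sphere gives $\nu>4$. ∎

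Extend any height function $g$ on $J$ to $\Lambda$ by letting it drop by $2$ at each step away from $J$. Define
$$A_D(h,g)=\{x\in\Lambda:(h+g)(x)\ge\max(h+g)-D\},\qquad p_x^D(h)=\mu\{g:x\in A_D(h,g)\}.$$
The function $p^D_x$ measures how much $h$ looks like a peak at $x$. It vanishes when $\operatorname{dist}(x,J)>D$.

**Lemma 9.** *Let $D=n^\delta$ with $0<\delta<\frac14$. Then $\|p_x^{2D}\|^2\le D^2n^{-3/4}$ for all $x$ and large $n$. If $h,g$ are independent with law $\mu$, then $|A_{2D}(h,g)|\le D^3$ w.o.p.*

*Proof.* For the first claim we may assume $x\in J$, since moving $x$ to the nearest point of $J$ increases $p_x^{2D}$. Write the square using two independent copies of $g$. Then apply the first bound of Lemma 8 on the longer side of $x$.

For the second claim, fix a level $a$. Whenever the walk $h+g$ is in $[a-2D,a]$, it exceeds $a$ within $D^2$ further steps with probability at least $c$. So the probability that its maximum is $a$ and that it makes $D^3/2$ such visits is at most $Ce^{-cD}$. Sum over the polynomially many levels. At most $4D$ points of $A_{2D}$ lie outside $J$. ∎

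## 5. The reversed dynamics forgets peaks

Let $J^\circ$ be the set of sites of $J$ at distance at least $n^{1/20}$ from its ends. Put $\beta=(\nu-4)/4>0$.

**Lemma 10.** *Fix $0<\delta<1/100$. Put $\ell=n^{\delta/2}$ and $T=\ell^{3/2}$, and let $2\le D\le\sqrt\ell$. Suppose that $|u_x|\le p_x^D\,1\{x\in J^\circ\}$ pointwise. For large $n$ and all $v\in\mathsf H$,*
$$|\langle v,P_T\nabla^*u\rangle|\le D^\nu\ell^{-\beta}n^{-1/4}\|\nabla v\|+n^{-10}\|v\|.$$

*Proof.* Let $h_s$ be the process with semigroup $P_s^*$, started from $h\sim\mu$. Then $-h_s$ is TASEP with density $1-\varrho$. Let $h^x_s$ start from $\sigma_xh$ and use the same clocks. Let $\mathcal S_x$ be the event $h_T^x\ne h_T$.

Fix a small $\varepsilon>0$. Partition $J^\circ$ into intervals $Q$ with lengths in $[\ell,2\ell]$. Let $\hat Q$ be the $2\ell n^\varepsilon$-neighbourhood of $Q$. On $\mathcal G_T$ the ends of $\Lambda$ have no effect near $Q$, so there we may use TASEP on $\mathbb Z$.

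**Step 1: a flip survives only in a valley.** Suppose that $h_T^x(y)\ne h_T(y)$. The function $-h+W_T(\cdot,y)$ has constant parity, and the flip changes it by $2$ at $x$ only. So $x$ maximizes this function. By Lemma 6, w.o.p. every such $y$ satisfies $|y-x|\le2\ell n^\varepsilon$. In particular,
$$h_T^x=h_T\ \text{ outside }\hat Q\quad\text{for all }x\in Q,\text{ w.o.p.}\tag{8}$$

Next we compare with two stationary processes, in the manner of [BBS]. Put $\Delta=\ell^{-1/2}n^{2\varepsilon}$. Take $g^\pm$ with the two-species law at densities $\frac12\pm\Delta$, independent of everything else. Let $\hat g^\pm$ be their reversed-clock evolutions at time $T$. This pair has the same law of increments and is independent of $h$.

By Lemma 6, w.o.p., for every $z$ within $2\ell$ of $Q$, the maximum defining $\hat g^\pm(z)$ is attained at a point $y^\pm(z)$ within $\ell n^\varepsilon$ of $z\pm2\ell n^{2\varepsilon}$. Thus $y^-(z)\le y\le y^+(z)$. For $z\ge x$, (5) gives
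$$\hat g^-(z)-\hat g^-(x)\le W_T(z,y^-(z))-W_T(x,y^-(z))\le W_T(z,y)-W_T(x,y)\le h(z)-h(x).$$
For $z\le x$ the same holds with $\hat g^+$. So w.o.p. $\mathcal S_x$ implies the event
$$\mathcal V_x:\qquad h(z)-h(x)\ge\begin{cases}\hat g^-(z)-\hat g^-(x),&x\le z\le x+2\ell,\\ \hat g^+(z)-\hat g^+(x),&x-2\ell\le z\le x.\end{cases}$$

Each $x\in Q$ for which $\mathcal V_x$ holds is a weak record of the walk $\hat g^+-h$ on $Q$. After a weak record, the next step raises the running maximum with probability at least $c$. The range of this walk on $Q$ is at most $C\ell^{1/2}n^{2\varepsilon}$ w.o.p. Hence
$$\#\{x\in Q:\mathcal V_x\text{ holds}\}\le\ell^{1/2}n^{3\varepsilon}\quad\text{w.o.p.}\tag{9}$$

**Step 2: cancellation.** Put $a_x=\nabla_xu_x$. It is odd under $\sigma_x$, and $|a_x|\le p_x^{D+2}$. We have
$$\langle v,P_T\nabla^*u\rangle=\sum_Q\sum_{x\in Q}E\big[\overline{v(h_T)}\,a_x(h)\big].$$
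The map $h\mapsto\sigma_xh$ preserves $\mu$ and $\mathcal S_x$, and it exchanges $h_T$ with $h_T^x$. This has two consequences. By (8), replacing $v$ with $v-E_{\hat Q}v$ costs only a negligible multiple of $\|v\|$. Also, the contribution of the complement of $\mathcal S_x$ is exactly zero.

Now use Cauchy–Schwarz, stationarity, (2) and (9). Up to a negligible multiple of $\|v\|$, the absolute value of the sum is at most
$$\Big(\sum_Q\|v-E_{\hat Q}v\|^2\Big)^{1/2}\Big(\sum_QE\Big|\sum_{x\in Q}a_x1_{\mathcal S_x}\Big|^2\Big)^{1/2}\le n^{C\varepsilon}\|\nabla v\|\Big(\ell^{5/2}\sum_{x\in J^\circ}E\big[(p_x^{D+2})^21_{\mathcal V_x}\big]\Big)^{1/2}.\tag{10}$$

**Step 3: a site is rarely both a peak and a valley.** Write $(p_x^{D+2})^2$ using independent copies $g,g'$. By (7), the expectation factors into the two sides of $x$. Let $d_-,d_+$ be the distances from $x$ to the ends of $J$, each truncated at $n$.

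On the right of $x$, let $S^1,\dots,S^4$ be the increments from $x$ of $\hat g^-,h,-g,-g'$. They satisfy the second event of Lemma 8, with tolerance $D+2$, for $r=\lfloor\Delta^{-2}\rfloor$ steps. At that time they are w.o.p. within $\sqrt\ell$ of zero. Their subsequent increments then satisfy the first event, with tolerance $C\sqrt\ell$, for $d_+-r$ steps. So this side contributes at most
$$n^{C\varepsilon}(D^2/\ell)^{\nu/2}(\ell/d_+)^{3/4}.$$
The left side is treated in the same way.

We have $\sum_x(d_-d_+)^{-3/4}\le n^{-1/2+\varepsilon}$. So the last bracket in (10) is at most
$$n^{C\varepsilon}D^{2\nu}\,\ell^{5/2-\nu+3/2}\,n^{-1/2}=n^{C\varepsilon}D^{2\nu}\ell^{-4\beta}n^{-1/2}.$$
Choose $\varepsilon$ small compared with $\beta\delta$. ∎

## 6. Proof of Proposition 5

We show inductively that each $w^{(k)}$ is close to a function that feels only the peaks of $h$.

Given $g_1,\dots,g_m$, write $A_D(h)=\bigcup_jA_D(h,g_j)$. Each $h+g_j$ is $3$-Lipschitz. Therefore $|A_D(h)|\ge D/3$ for $D\le n$, and
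$$x'\in A_D(h'),\quad |x-x'|\le r,\quad\|h-h'\|_\infty\le r\quad\Longrightarrow\quad x\in A_{D+5r}(h).\tag{11}$$

**Definition.** A function $w\in\mathsf H$ has *type* $(D,k)$ if some probability space carries a random $\Psi\in\mathsf H$ and random height functions $g_1,\dots,g_m$ on $J$ such that:

* $w=\mathbf E\Psi$;
* the increments of each $g_j$ have law at most $D\mu$;
* for all $h$ and $x$,
$$|\Psi(\sigma_xh)-\Psi(h)|\le n^{-1/2}|A_D(h)|^k\,1\{x\in A_D(h)\}.\tag{12}$$

The functions of a given type form a convex set. A sequence of families $(w_s)_{s\le\tau}$, indexed by $n$, is *$k$-good* if the following holds. For every $\delta>0$ there are families $(w'_s)$, with each $w_s'$ of type $(n^\delta,k)$, such that $\|\nabla(w-w')\|_\tau\to0$.

Proposition 5 follows by induction from the next two lemmas.

**Lemma 11.** *$w^{(0)}$ is $1$-good.*

*Proof.* We have $w_s^{(0)}(h)=E_h\exp(in^{-1/2}\sum_j\xi_jh_{s+s_j}(y_j))$. By Lemma 7 we may use TASEP on $J$, at negligible cost.

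Fix $\varepsilon>0$. Choose $M$ so that, with $\mu$-probability at least $1-\varepsilon^2$,
$$h(z)-h(y_j)\le\varepsilon\sqrt n+M|z-y_j|/\sqrt n\quad\text{for all }z,j.$$
Let $g_j$ be a $\mu$-walk with $g_j(y_j)=0$, conditioned to stay below $\varepsilon\sqrt n-M|z-y_j|/\sqrt n$ on $J$. Splitting $J$ into blocks of length $n$ shows that this event has probability at least $e^{-C|J|/n}=n^{-o(1)}$.

Define $w'_s$ by replacing each $h_{s+s_j}(y_j)$ with $\max(h_{s+s_j}+g_j)$. By stationarity, the error at $s=0$ has norm at most $C\varepsilon$, with $C$ independent of $\varepsilon$. The error evolves under TASEP on $J$. For functions of $h|_J$, the norm of $\nabla_x$ is at most that of its version on $J$. So (3) on $J$ gives $\limsup\|\nabla(w^{(0)}-w')\|_\tau\le C\varepsilon$.

By (4), $w_s'=\mathbf E\Psi$ with
$$\Psi(h)=\exp\Big(in^{-1/2}\sum_j\xi_j\max(h+\hat g_j)\Big),$$
where $\hat g_j$ is a TASEP evolution of $g_j$. Since $\mu$ is invariant, the law of its increments is at most $n^{o(1)}\mu$. A flip at $x$ changes $\max(h+\hat g_j)$ by at most $2$, and only if $x\in A_2(h,\hat g_j)$. So $w'_s$ has type $(n^\delta,1)$ for large $n$. Let $\varepsilon\to0$ slowly. ∎

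**Lemma 12.** *If $w$ is $k$-good, then $\tilde w=Gb\nabla w$ is $(k+3)$-good and $\sup_{s\le\tau}\|\tilde w_s\|\to0$.*

*Proof.* Fix $0<\delta<1/100$, and take $\ell,T$ as in Lemma 10. Put $D=n^{\delta'}$, where $\delta'>0$ is small in terms of $\delta$ and $k$. Exponents $C$ below may depend on $k$, but not on $\delta'$. By (3) we may assume that each $w_s$ has type $(D,k)$.

Put $u=b\nabla w$. Split $G=G^{\rm sh}+G^{\rm lg}$, where
$$(G^{\rm sh}u)_s=\int_0^{s\wedge T}P_r\nabla^*u_{s-r}\,dr.$$

**The short part has type $(n^\delta,k+3)$, up to a negligible error.** Let $\Psi$ satisfy (12). By Lemma 4 and (11), $B\Psi$ is a sum of local terms indexed by sites $y$. Each term is bounded by $Cn^{-1/2}|A_{D+C}(h)|^k1\{y\in A_{D+C}(h)\}$.

Suppose that $x\notin A_{2D}(h)$. The terms near $x$ vanish at both $h$ and $\sigma_xh$. The other terms are unchanged by $\sigma_x$. Indeed, $\sigma_x$ commutes with their local operators, and it leaves $\Psi$ unchanged at configurations within bounded distance of $h$. Hence, for every $x$,
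$$|B\Psi(\sigma_xh)-B\Psi(h)|\le Cn^{-1/2}|A_{2D}(h)|^{k+1}1\{x\in A_{2D}(h)\}.$$

Now run TASEP from $h$ and $\sigma_xh$ for a time $r\le T$. The two results are ordered and differ by at most $2$. On $\mathcal G_T$ they are joined by at most $CT$ flips within distance $CT$ of $x$, through configurations within $CT$ of $h$. By (11), a flip at $x$ changes the function $h\mapsto(s\wedge T)1_{\mathcal G_T}B\Psi(h_r)$ by at most
$$CT^2n^{-1/2}|A_{CT}(h)|^{k+1}1\{x\in A_{CT}(h)\}.$$
Since $T=n^{3\delta/4}$ and $|A_{n^\delta}|\ge n^\delta/3$, this implies (12) with parameters $(n^\delta,k+3)$. Average over $r$ and over the clocks. The complement of $\mathcal G_T$ contributes negligibly, because $B\Psi$ is polynomially bounded.

**Decomposition of $u$.** It remains to prove that $\|\nabla G^{\rm lg}u\|_\tau\to0$ and $\sup_s\|(Gu)_s\|\to0$. By (11), (12) and the second claim of Lemma 9,
$$|u_{s,x}|\le n^{-1/2}D^Cp_x^{2D}+e_{s,x},$$
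where $\|e_{s,x}\|$ is negligible. Write $u=u^{\rm in}+u^{\rm ed}$. Here $u^{\rm in}$ is obtained by restricting $u$ to $J^\circ$ and truncating its modulus at $n^{-1/2}D^Cp_x^{2D}$.

**The edge part.** Only $O(n^{1/20})$ sites outside $J^\circ$ have $p_x^{2D}\not\equiv0$. By Lemma 9,
$$\int_0^\tau\Big(\sum_x\|u^{\rm ed}_{s,x}\|\Big)^2ds\le D^Cn^{3/2-1+1/10-3/4}=D^Cn^{-3/20}.$$
This bounds both $\|u^{\rm ed}\|_\tau^2$ and $\|\nabla^*u^{\rm ed}\|_\tau^2$. By (3), $Gu^{\rm ed}$ tends to zero in both norms of interest. By Cauchy–Schwarz and (3),
$$\|\nabla G^{\rm sh}u^{\rm ed}\|_\tau^2\le T\|\nabla^*u^{\rm ed}\|_\tau^2\to0.$$
Hence $\|\nabla G^{\rm lg}u^{\rm ed}\|_\tau\to0$ as well.

**The interior part.** The function $z_s=(G^{\rm lg}u^{\rm in})_{s+T}$ solves $\partial_sz=L^0z+P_T\nabla^*u^{\rm in}_s$, with $z_0=0$. By (1) and Lemma 10,
$$\tfrac d{ds}\|z_s\|^2\le-\|\nabla z_s\|^2+D^C\ell^{-\beta}n^{-3/4}\|\nabla z_s\|+n^{-9}\|z_s\|.$$
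Integrating over a time at most $Rn^{3/2}$ gives
$$\sup_{s\le\tau}\|(G^{\rm lg}u^{\rm in})_s\|^2+\|\nabla G^{\rm lg}u^{\rm in}\|_\tau^2\le D^C\ell^{-2\beta}+o(1).$$
This tends to zero if $\delta'$ is small. Finally, (3) and Lemma 9 give
$$\|(G^{\rm sh}u^{\rm in})_s\|^2\le\int_{(s-T)_+}^s\|u_r^{\rm in}\|^2dr\le TD^Cn^{-3/4}\to0.\qquad∎$$

This completes the proof of Theorem 1.

## 7. Proof of Theorem 3

We use three known facts.

* **(F1)** Theorem 3 holds for TASEP, that is, for $\lambda=\gamma=0$. The landscape $\mathcal L^\kappa$ is continuous, and $\mathcal L^\kappa(x,0;y,t)=-(x-y)^2/t+o(x)$ as $x\to\infty$. See [Zh] and [DZ, Theorems 1.3 and 1.6, §4.2].
* **(F2)** As $\kappa\to+\infty$, $\mathcal L^\kappa(0,0;0,t)\to+\infty$ in probability. As $\kappa\to-\infty$, it converges in law to $\mathcal L^{-\infty}(0,0;0,t)$, which is $t^{1/3}$ times a multiple of a GSE Tracy–Widom variable. See [BR, BBCS, DZ].
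* **(F3)** For ASEP with $h_0(x)=-x$, fixed $\gamma>0$ and fixed $\alpha>\gamma+\frac12$, $H_t(0)$ converges to this same GSE law [He, Theorem 1.1].

### 7.1 Two coupling lemmas

In the basic coupling, a down clock at $x$ sets $h(x)=\max_{x'\sim x}h(x')-1$. An up clock sets $h(x)=\min_{x'\sim x}h(x')+1$. The rates are $(1+\lambda,\lambda)$ in the bulk and $(\alpha,\gamma)$ at $0$. Heights and particle configurations stay ordered. Raising $\alpha$ or lowering $\gamma$ adds particles and lowers heights.

For $\eta^1\le\eta^2$, call $x\ge1$ *free* if $\eta^1$ and $\eta^2$ differ at both $x$ and $x+1$. A ring at a free site changes neither $h^1$ nor $h^2$. A ring at $x$ does not change whether $x$ is free.

The first lemma uses the blocking measure in the manner of [BS, ACH].

**Lemma 13.** *Let $h^1,h,h^2$ have the same parity, with $\eta^1_0\le\eta_0\le\eta_0^2$ and $h_0=\max(h_0^1,h_0^2)$. Run them in the basic coupling, allowing $h^2$ a larger entry rate. For $s\le n^2$, w.o.p.,*
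$$h_s\le\max(h^2_s,\ h^1_s+K_s)+\log^2n,\qquad K_s=h_s(0)-h^1_s(0).$$
*If all rates are equal, $K_s$ may be replaced by $0$.*

*Proof.* For even $K$, define $\phi^K_s$ on $2\mathbb Z$, starting from $\phi^K_0(k)=\max(k,K)$. Suppose a clock rings at a free site $x$, and put $k=(h^2-h^1)(x)$. For a down ring, replace $\phi(k)$ by $\max(\phi(k-2),\phi(k+2)-2)$. For an up ring, replace it by $\min(\phi(k-2)+2,\phi(k+2))$. Then $\phi_s^K\ge\phi_0^K$, and $\phi^K_s$ is nondecreasing in $K$. Also, $K_s$ is nonnegative and nondecreasing in $s$.

We claim that $h_s-h^1_s\le\phi_s^{K_s}(h^2_s-h^1_s)$ at all sites. This holds initially, and we check each kind of update.

* At a free site, $h-h^1$ is updated by the same monotone rule as $\phi$, and no other site has level $k$.
* At a bulk site that is not free, the pair $(h-h^1,h^2-h^1)$ after the update equals its value at a neighbour.
* At $0$, we have $h-h^1=K_s\le\phi^{K_s}$.

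With equal rates, a ring at $0$ copies the pair from site $1$. So in that case the claim also holds with $K=0$.

Given $(h^1,h^2)$, the region between $\phi^K_s$ and $\phi_0^K$ is a Young diagram. At a prescribed, time-dependent set of positions, boxes are added at rate $\lambda$ and removed at rate $1+\lambda$. The probability measure proportional to $(\lambda/(1+\lambda))^{\rm area}$ is reversible for the update at each position. By monotonicity it dominates the diagram. Hence $\sup_k(\phi_s^K-\phi_0^K)$ has an exponential tail. Take a union bound over $0\le K\le n^3$. ∎

**Lemma 14.** *Let $0\le d\le a$, $0\le d'\le a'$ and $d+d'\le\gamma$. Give $h^1,h,h',h^2$ the respective boundary rates*
$$(\alpha,\gamma),\quad(\alpha+a,\gamma-d),\quad(\alpha+a',\gamma-d'),\quad(\alpha+a+a',\gamma-d-d').$$
*Suppose that initially $\eta^1\le\eta,\eta'\le\eta^2$ and $h+h'\le h^1+h^2$. There is a coupling in which these inequalities persist and $(h^1,h,h^2)$ is in the basic coupling.*

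*Proof.* Put $Z=h^1+h^2-h-h'$. Split each bulk down clock into clocks of rates $1$ and $\lambda$. At free sites, let $h'$ interchange the roles of the two clocks of rate $\lambda$. This preserves its law and the particle ordering.

After a ring at a bulk site that is not free, $Z$ equals its value at a neighbour. At a free site $x$, the sum $h^1+h^2$ is constant on $\{x-1,x,x+1\}$, and at least one of $h,h'$ makes a down update. So afterwards $(h+h')(x)\le\max_\pm(h+h')(x\pm1)$. That is, $Z(x)\ge\min_\pm Z(x\pm1)$.

At the boundary, use common clocks of rates $(\alpha,\gamma)$. These give $Z(0)=Z(1)$. In addition, fill site $1$ in $h$ and $h^2$ immediately after a randomly chosen subfamily of exit rings of rate $d$, and at independent times of rate $a-d$. Do the same for $h'$ and $h^2$, with $a',d'$ and a disjoint subfamily. After a filling of the first kind, $Z(0)-Z(1)=2(\eta'(1)-\eta^1(1))\ge0$. The second kind is symmetric. So $Z\ge0$ persists. ∎

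For an interval $I$, call $h^I=\max_{z\in I}(h(z)-|\cdot-z|)$ a *piece* of $h$. It lies below every height function that dominates $h$ on $I$. Cut the half-line into a bounded number of intervals with shared endpoints. Repeated use of Lemma 13 gives:

> **(P)** W.o.p., the evolution of $h$ is within $C\log^2n$ of the maximum of the evolutions of its pieces.

### 7.2 The proof

A *conditioned equilibrium* is a $\mu$-walk with a deterministic starting height, conditioned on an event whose probability is bounded below. By Theorem 1, ASEP and TASEP started from it have the same limit points.

Fix finitely many space-time points. Inequalities between limit points refer to the stochastic order. Steps 2, 3 and 5 assume $\kappa\in\mathbb R$.

**Step 1: the boundary height.** We first extend (F3) to $\gamma=0$. Apply Lemma 14 to empty data, with rates $(\alpha-2a,2a)$, $(\alpha-a,a)$, $(\alpha-a,a)$, $(\alpha,0)$ and small $a$. Then $h,h'\le h^1$ and $h+h'-h^1\le h^2\le h^1$.

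Ordered variables with the same limit law have a difference that tends to zero in probability. By (F3) this applies to $H^1_t(0)-H_t(0)$ and to $H^1_t(0)-H'_t(0)$. So $H^2_t(0)$ has the same limit. By monotonicity, $H_t(0)-H_0(0)$ is tight from below for all initial data and all bounded boundary rates.

**Step 2: if $H_0\le C(1+x)$, then $H_t(y)$ is tight from above, uniformly in the data.** Choose $\kappa'<\min(\kappa,-C)$. Let $h^1,h^2$ be ordered equilibrium processes with parameters $\kappa,\kappa'$, started at height $0$. Let $h$ have the data of $h^2$ and the rates of $h^1$. Let $h'$ have the data of $h^1$ and the rates of $h^2$. Lemma 14 gives
$$(h_s-h_s^2)(y)\le(h_s-h^2_s)(0)\le(h^1_s-h'_s)(0).\tag{13}$$
By Corollary 2 and Step 1, $H_t(y)$ is tight from above for this $h$. Its initial profile has drift $-2\kappa'>C$. So it dominates $C(1+x)$ after a tight vertical shift, and the claim follows.

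**Step 3: the upper bound.** Cut the initial data at the rescaled position $A$. The right piece lies below $(C+1)x+C-A$. By Step 2, its evolution tends to $-\infty$ in probability as $A\to\infty$, uniformly for large $n$.

Take a Lipschitz function $\phi\ge f$ and $\varepsilon>0$. For large $n$, $H_0\le\phi+\varepsilon$ on $[0,A]$. Fix $C'>\operatorname{Lip}\phi+2|\kappa|$. There is a conditioned equilibrium that lies above $\phi+\varepsilon$ on $[0,A]$ and below $\phi_A=\phi+3\varepsilon+C'(x-A)_+$ everywhere. It dominates the left piece, and its limit points are at most $\mathfrak h^\kappa(\phi_A)$.

Use (P), and let $A\to\infty$, then $\varepsilon\to0$ and $\phi\downarrow f$. By (F1), every limit point of $H$ is at most $\mathfrak h^\kappa(f)$.

**Step 4: a wedge spreads.** Let $h^*$ start from $-x$, with rates $(\alpha^*,0)$ for a large constant $\alpha^*$. We claim that for each $\varepsilon>0$ there are $\delta,y_0\in(0,\varepsilon)$ such that
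$$\liminf P\big(H^*_\delta\ge-\varepsilon\text{ on }[0,y_0]\big)\ge1-\varepsilon.\tag{14}$$
By Step 1, $H_\delta^*(0)$ is close to $0$ with high probability when $\delta$ is small. Fix such a $\delta$. It remains to bound the increments of $H^*_\delta$ from below.

Take $\kappa'$ large and put $\varrho'=\varrho(\kappa')$. Couple four processes with exit rate $0$, all started at height $0$:

| process | initial density | entry rate |
|---|---|---|
| $h^1$ | $0$ | $\varrho'$ |
| $h^3$ | $\varrho'$ | $\varrho'$ |
| $h$ | $1/2$ | $\varrho'$ |
| $h^2$ | $1/2$ | $1/2$ |

We may arrange $h_0=h_0^2$, $\eta^1\le\eta^3\le\eta\le\eta^2$ and $h\ge h^3$.

The processes $h^2,h^3$ are in equilibrium. By Corollary 2 and (F2), $H^3_\delta(0)>H^2_\delta(0)+2$ with high probability when $\kappa'$ is large. Both profiles are random walks. So for small $y_0$, with high probability, on $[0,y_0]$ we have
$$H_\delta\ge H^3_\delta>H^2_\delta+1\qquad\text{and}\qquad H^3_\delta-H^3_\delta(0)\ge-\varepsilon/3.$$
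On this event the maximum in Lemma 13 is attained by its second term. Hence, for $y\le y_0$,
$$H^1_\delta(y)-H^1_\delta(0)\ge H_\delta(y)-H_\delta(0)-o(1)\ge H^3_\delta(y)-H^3_\delta(0)-o(1).$$
Since $\eta^*\ge\eta^1$, this proves (14).

**Step 5: the lower bound.** For any site $z$, we have $h_s(z+\cdot)\ge h_0(z)+h^*_s$ for a suitable copy of $h^*$. To see this, include the down clock at $z$ in the entry clock of $h^*$.

Take $x_1<\dots<x_k$ with $f(x_i)>-\infty$. Apply (14) at lattice points that approach $x_i$ and along which $H_0\to f(x_i)$. With probability at least $1-k\varepsilon-o(1)$,
$$H_\delta\ge f(x_i)-2\varepsilon\quad\text{on }I_i=[x_i+y_0/3,\ x_i+2y_0/3],\quad\text{for all }i.$$

At time $\delta$, start an independent conditioned equilibrium with three properties:

* it is at most $f(x_i)-2\varepsilon$ on $I_i$;
* it is at least $f(x_i)-3\varepsilon$ at the midpoint of $I_i$;
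* it is at most $-M+(2|\kappa|+1)x$ outside the interiors of the $I_i$.

Its limit points are at least
$$\max_i\big[f(x_i)-3\varepsilon+\mathcal L^\kappa(x_i+y_0/2,\delta;\,\cdot\,)\big].$$
Its pieces on the $I_i$ lie below $H_\delta$. By Step 2, the evolutions of its other pieces tend to $-\infty$ as $M\to\infty$. By (P), the displayed lower bound passes to $H$, up to probability $k\varepsilon$.

Let $\varepsilon\to0$. Then let the points $(x_i,f(x_i))$ run through a countable dense subset of the graph of $f$. Every limit point of $H$ is at least $\mathfrak h^\kappa(f)$. Together with Step 3, this proves the theorem for $\kappa\in\mathbb R$.

**Step 6: $\kappa=-\infty$.** Let $h^2$ be the given process. Let $h$ have the same data and a finite parameter $\kappa'$. Let $h^1,h'$ start from $-x$, with the rates of $h,h^2$ respectively. Lemma 14 again gives (13), and the left side of (13) is nonnegative.

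The right side is a difference of two ordered variables. By the case already proved and Step 1, their rescaled limit laws are those of $\mathcal L^{\kappa'}(0,0;0,t)$ and $\mathcal L^{-\infty}(0,0;0,t)$. By (F2), $H_t(y)-H^2_t(y)\to0$ in probability as $n\to\infty$ and then $\kappa'\to-\infty$.

The same argument applies to TASEP, where by (F1) it shows that $\mathfrak h^{\kappa'}(f)\Rightarrow\mathfrak h^{-\infty}(f)$. Hence $H^2\Rightarrow\mathfrak h^{-\infty}(f)$. ∎
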